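\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{example}{Example}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\N}{{\bf n}}
\newcommand{\M}{{\bf m}}
\newcommand{\x}{{\bf x}}
\newcommand{\y}{{\bf y}}
\newcommand{\X}{{\bf X}}
\newcommand{\Y}{{\bf Y}}
\newcommand{\one}{{\bf 1}}
\newcommand{\bbs}{\mathbb{S}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\renewcommand{\refname}{Bibliography}

\title{The van den Berg--Kesten--Reimer Inequality for Arbitrary Adapted Couplings, with Applications}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The BKR inequality and its dual, due to Kahn, Saks and Smyth, compare two ways of coupling two samples from a product measure: making them equal and making them independent. We show that neither the number of samples nor the choice of couplings matters. Let $(\X^1,\ldots,\X^m)$ and $(\Y^1,\ldots,\Y^m)$ be any two couplings of $m$ samples that are built one coordinate at a time, where the next coordinate and its joint law may depend on everything drawn so far. Then for arbitrary events in a finite product space,
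$$
\Pr(\X^1\in A_1,\ldots,\X^m\in A_m \mbox{ disjointly})\le \Pr(\Y^1\in A_1,\ldots,\Y^m\in A_m).
$$
The certificates may even overlap, provided that no two of them can fail in the same coordinate, and this condition cannot be weakened. The functional form holds on general product spaces in the increasing convex order, and in no stronger integral order.

The proof does not use Reimer's theorem. It treats the two couplings as two specializations of one family of matrices, and so gives a short new proof of that theorem. Consequences include the dual inequality for any number of events, a local lemma that needs no dependency graph, and convex order bounds for disjoint occurrences and assignment problems.
\end{abstract}

\section{Introduction}

Let $(S_i,\bbs_i,P_i)$, $i\in\N=\{1,\ldots,n\}$, be probability spaces with product $(S,\bbs,P)$, and write $\M=\{1,\ldots,m\}$. For $\x\in S$ and $K\subseteq\N$, let $[\x]_K$ be the set of $\y\in S$ that agree with $\x$ on $K$. We call $K$ a \emph{certificate} for $A$ at $\x$ when $[\x]_K\subseteq A$. We say that $\x^1\in A_1,\ldots,\x^m\in A_m$ \emph{disjointly} if there are pairwise disjoint sets $K_1,\ldots,K_m$ such that $K_r$ is a certificate for $A_r$ at $\x^r$. The two basic results on this notion can be written as follows.

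\begin{theorem}[\cite{vbk,reim,kss}]\label{known}
Let $S$ be finite and let $\X,\X'$ be independent with law $P$. For all $A,B\subseteq S$,
\begin{align}
\Pr(\X\in A,\ \X\in B\mbox{ disjointly})&\le\Pr(\X\in A,\ \X'\in B),\label{bkr}\\
\Pr(\X\in A,\ \X'\in B\mbox{ disjointly})&\le\Pr(\X\in A,\ \X\in B).\label{kss}
\end{align}
\end{theorem}

Inequality (\ref{bkr}) is the BKR inequality. Van den Berg and Kesten \cite{vbk} proved it for increasing events and conjectured the general case, which Reimer \cite{reim} settled; see \cite{bcr} for an exposition. Inequality (\ref{kss}) is the dual inequality that Kahn, Saks and Smyth \cite{kss} used to prove Rudich's conjecture. Both are derived from a third inequality of the same shape, Reimer's lemma. There $P$ is uniform on $\{0,1\}^n$, and $\X'$ in (\ref{bkr}) is replaced by the antipode of $\X$ (see also \cite{vbf,tal} for increasing events).

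Goldstein and Rinott \cite{gori} extended (\ref{bkr}) and (\ref{kss}) from events to functions on general product spaces; for events in such spaces see \cite{agh}. They give the first inequality for any number of functions and the dual for two. Indeed (\ref{kss}) does not iterate, since passing to $A\cap B$ loses the certificates that a third event would have to avoid. For monotone functions they also obtain a stochastic ordering. Other refinements likewise assume monotonicity: the stochastic domination of Baron and Kahn \cite{bk}, the interpolation between couplings of Radhakrishnan and Tassion \cite{rt}, and the decision tree inequalities of Gladkov \cite{glad}.

Our purpose is to prove one inequality, for arbitrary events and any number of them, in which the two couplings can be chosen freely.

An \emph{array} is a collection $X=(X_i^r)_{i\in\N,r\in\M}$ with $X_i^r\in S_i$. Its columns $\X^r=(X_1^r,\ldots,X_n^r)$ are the \emph{samples}, and $X_i=(X_i^1,\ldots,X_i^m)$ is its $i$th \emph{row}.

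\begin{definition}\label{adapted}
A random array $X$ is an \emph{adapted coupling} if there are a filtration ${\cal F}_0\subseteq\cdots\subseteq{\cal F}_n$ and a random ordering $I_1,\ldots,I_n$ of $\N$ with the following properties. Each $I_k$ is ${\cal F}_{k-1}$ measurable. For all $k,i,r$ and $D\in\bbs_i$, the event $\{I_k=i,X_i^r\in D\}$ belongs to ${\cal F}_k$, and
$$
\Pr(I_k=i,\ X_i^r\in D\mid{\cal F}_{k-1})=\one(I_k=i)\,P_i(D).
$$
\end{definition}

Thus the rows are drawn one at a time. The choice of the next row and the dependence among its entries are unrestricted, as long as each entry has the correct conditional law. Every sample then has law $P$ (see Section \ref{appendix}). Any array with independent rows and the correct marginals qualifies. Examples are the \emph{diagonal} coupling $\X^1=\cdots=\X^m$, the \emph{independent} coupling, and antithetic couplings. So are couplings that explore part of a configuration and then switch to another rule on the rest.

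We also weaken disjointness. A \emph{box} is a set $R=\prod_iR_i$ with $R_i\in\bbs_i$.

\begin{definition}\label{separated}
Boxes $R^1,\ldots,R^m$ are \emph{separated} for $X$ if
$$
\Pr(X_i^r\notin R_i^r,\ X_i^s\notin R_i^s)=0\quad\mbox{for all $i$ and all $r\ne s$.}
$$
We say that $\X^1\in A_1,\ldots,\X^m\in A_m$ \emph{separately} if there are separated boxes with $\X^r\in R^r\subseteq A_r$ for all $r$.
\end{definition}

On a finite space, cylinders $[\x^r]_{K_r}$ with pairwise disjoint $K_r$ are separated for every $X$, because in each coordinate all but one of them have the full side $S_i$. So events that occur disjointly occur separately.

\begin{theorem}\label{events}
Let $S$ be finite and let $X$ and $Y$ be any two adapted couplings. For all $A_1,\ldots,A_m\subseteq S$,
\begin{equation}\label{main}
\Pr(\X^1\in A_1,\ldots,\X^m\in A_m\mbox{ separately})\le\Pr(\Y^1\in A_1,\ldots,\Y^m\in A_m).
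\end{equation}
\end{theorem}

Taking $X$ diagonal and $Y$ independent gives BKR. Exchanging them gives the dual inequality, now for any $m$. Taking $Y$ antithetic gives Reimer's lemma. The overlap allowed in Definition \ref{separated} brings in Harris's inequality \cite{harris} on products of chains as well (Example \ref{paths}).

The two couplings need not draw their rows in the same order. Hence the left side of (\ref{main}) may be maximized, and the right side minimized, over all strategies. This gains something already for two fair bits. If $A_1=\{x_2=0\}$ and $A_2=\{x_2=x_1\}$, every $Y$ with independent rows gives the bound $1/4$. Setting $Y_2^2=Y_2^1+Y_1^2+1 \pmod 2$ after drawing the first row gives the correct value $0$.

We turn to functions, with the spaces $S_i$ now arbitrary. Call a tuple $(h^1,\ldots,h^m)$ of measurable functions $S\to[0,\infty)$ \emph{admissible} for $X$ if either
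\begin{enumerate}
\item[(i)] the functions depend on pairwise disjoint sets of coordinates, or
\item[(ii)] $h^r=c_r\one_{R^r}$ for constants $c_r$ and boxes $R^r$ that are separated for $X$.
\end{enumerate}

\begin{theorem}\label{functions}
Let $X$ and $Y$ be adapted couplings. Let $(h_\alpha^1,\ldots,h_\alpha^m)$, $\alpha\in{\cal A}$, be a nonempty finite or countable family of tuples admissible for $X$. Let $f^r:S\to[0,\infty]$ be measurable, with $h_\alpha^r\le f^r$ almost surely under $P$ for all $\alpha$ and $r$. Then for every increasing convex $\varphi:[0,\infty)\to[0,\infty)$,
$$
E\,\varphi\Big(\sup_\alpha\sum_{r=1}^mh_\alpha^r(\X^r)\Big)\le E\,\varphi\Big(\sum_{r=1}^mf^r(\Y^r)\Big).\eqno{(a)}
$$
Moreover,
$$
E\Big\{\sup_\alpha\prod_{r=1}^mh_\alpha^r(\X^r)\Big\}\le E\Big\{\prod_{r=1}^mf^r(\Y^r)\Big\}.\eqno{(b)}
$$
\end{theorem}

Here `increasing' means nondecreasing, $\varphi(\infty)$ is the limit of $\varphi$, and $0\cdot\infty=0$. Inequality $(a)$ says that the two variables are ordered in the increasing convex order $\le_{icx}$; see \cite{ss}.

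Both frameworks of \cite{gori} are of type (i). In the first, $h^r_\alpha$ runs over a given collection with supremum $f^r$. In the second, $f^r$ is given and one uses $\underline f^r_K(\x)$, the essential infimum of $f^r$ over the coordinates outside $K$, with those in $K$ fixed at their values in $\x$. For instance, $(b)$ with $X$ independent and $Y$ diagonal reads as follows.

\begin{corollary}\label{dual}
If $\X^1,\ldots,\X^m$ are independent with law $P$ and $f^1,\ldots,f^m$ are non-negative and measurable, then
$$
E\Big\{\max\prod_{r=1}^m\underline f^r_{K_r}(\X^r)\Big\}\le E\Big\{\prod_{r=1}^mf^r(\X^1)\Big\},
$$
where the maximum is over pairwise disjoint $K_1,\ldots,K_m\subseteq\N$.
\end{corollary}

These results come from Theorem \ref{sdr}, which says that $m$ families of boxes have a common set of distinct representatives. From Reimer \cite{reim} we take the idea of attaching a tensor product of vectors to each configuration and proving that these tensors are linearly independent. We replace his particular vectors, and his use of an inner product, by vectors that depend on $m$ indeterminate matrices in each coordinate. Specializing the matrices according to $X$ proves linear independence, and letting them tend to the values given by $Y$ produces the representatives. A nonzero polynomial stays nonzero whichever specialization was used to detect it, and this is why the two couplings need have nothing to do with each other.

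Section \ref{appl} gives applications and Section \ref{proofs} the proofs. Section \ref{sharp} shows that neither separation nor convexity can be dropped. Measurability is treated in Section \ref{appendix}.

\section{Applications}\label{appl}

Except in Example \ref{assign}, the space $S$ is finite in this section.

\begin{example}\label{lll}
\textbf{A Local Lemma without a Dependency Graph.}
Let $A_1,\ldots,A_m$ have positive probability, and fix a certificate $K_r(\x)$ for each $r$ and each $\x\in A_r$. Let ${\cal K}_1,\ldots,{\cal K}_m$ be independent, where ${\cal K}_r$ is the certificate of a point drawn from $P(\,\cdot\mid A_r)$. Theorem \ref{events} with $X$ independent and $Y$ diagonal gives
\begin{equation}\label{lower}
P\Big(\bigcap_rA_r\Big)\ge\Pr({\cal K}_1,\ldots,{\cal K}_m\mbox{ are pairwise disjoint})\prod_rP(A_r).
\end{equation}
Put $\delta_r=\sum_{s\ne r}\Pr({\cal K}_r\cap{\cal K}_s\ne\emptyset)$. We claim that if $\delta_r\le1/4$ for all $r$, then
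\begin{equation}\label{local}
P\Big(\bigcap_rA_r\Big)\ge\prod_r(1-2\delta_r)P(A_r).
\end{equation}
The argument is the usual induction behind the local lemma \cite{el}, in the form used in \cite{ww}. Let $q(J)$ be the probability that the ${\cal K}_s$, $s\in J$, are pairwise disjoint. We show that $q(J)\ge(1-2\delta_r)q(J\setminus\{r\})$ for $r\in J$. By a union bound, independence, and the induction hypothesis,
$$
q(J\setminus\{r\})-q(J)\le\sum_{s\in J\setminus\{r\}}\Pr({\cal K}_r\cap{\cal K}_s\ne\emptyset)\,q(J\setminus\{r,s\})\le2\delta_r\,q(J\setminus\{r\}).
$$
Together with (\ref{lower}) this proves (\ref{local}).

For example, suppose that all certificates have at most $k$ elements and that $\sum_s\Pr(i\in{\cal K}_s)\le\gamma\le1/(4k)$ for every $i$. Then
$$
P\Big(\bigcap_rA_r\Big)\ge(1-2k\gamma)^m\prod_rP(A_r).
$$
The events may be rare and non-monotone, and each may depend on all $n$ coordinates. In that case neither the classical local lemma nor Harris's inequality applies.
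\end{example}

\begin{example}
\textbf{Insensitivity to the Coupling.}
Let $g_1,\ldots,g_m$ be functions on $S$. For each $r$ and $\x$, choose $K_r(\x)$ so that $g_r$ is constant on $[\x]_{K_r(\x)}$. Write $g(X)=(g_1(\X^1),\ldots,g_m(\X^m))$, and let $G$ be the event that the sets $K_r(\X^r)$ are pairwise disjoint. For any adapted $X,Y$ and any vector $a$, Theorem \ref{events} gives $\Pr(G,\ g(X)=a)\le\Pr(g(Y)=a)$. Summing over $a$,
$$
d_{TV}\big(g(X),g(Y)\big)\le\Pr(G^c).
$$
So if certificates rarely collide under one adapted coupling, the joint law of the outputs is nearly the same under all of them. With $X$ independent, no adapted strategy can move this law further from the product of its marginals than
$$
\sum_{r<s}\sum_iP(i\in K_r)P(i\in K_s).
$$
\end{example}

\begin{example}
\textbf{Counting Disjoint Occurrences.}
Let $D$ be the largest number of the events $A_1,\ldots,A_m$ that occur disjointly at a single sample $\X$. Baron and Kahn \cite{bk} showed that for increasing events $D$ is stochastically smaller than a sum of independent Bernoulli variables with means $P(A_r)$. For general events this is false, although the resulting Chernoff bound survives. Apply $(a)$ with $X$ diagonal to the indicators of $\{\x:[\x]_{K_r}\subseteq A_r\}$, over all pairwise disjoint $K_r$. For arbitrary events and every adapted $Y$ we obtain
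$$
D\le_{icx}\sum_r\one_{A_r}(\Y^r).
$$
Independent $Y$ transfers to $D$ every bound on increasing convex moments of a Bernoulli sum. A coupling that makes the indicators negatively dependent can give better bounds.
\end{example}

\begin{example}\label{assign}
\textbf{Assignments and Order Statistics.}
Suppose $n$ workers have independent types $X_1,\ldots,X_n$, and worker $i$ earns $c_{i,r}(X_i)\ge0$ on task $r\in\M$, where $m\le n$. Each injection $\pi:\M\to\N$ gives a tuple of type (i). Hence for every adapted $Y$,
$$
\max_\pi\sum_rc_{\pi(r),r}(X_{\pi(r)})\le_{icx}\sum_r\max_ic_{i,r}(Y_i^r).
$$
On the right each task takes its best worker, ignoring conflicts, from its own copy of the workforce. The copies may be coupled so as to make this sum as concentrated as possible. If the $X_i$ are non-negative with order statistics $X_{[1]}\ge\cdots\ge X_{[n]}$, then in particular
$$
X_{[1]}+\cdots+X_{[m]}\le_{icx}\sum_rY^r_{[1]}\quad\mbox{and}\quad E\prod_rX_{[r]}\le E\prod_rY^r_{[1]},
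$$
where $Y^r_{[1]}=\max_iY_i^r$. For independent $Y$ the second bound is in \cite{gori}.
\end{example}

\begin{example}\label{paths}
\textbf{Two-Sided Certificates and Passage Times.}
Let each $S_i$ be totally ordered and let $X$ be diagonal. Say that $(K^+,K^-)$ certifies $A$ at $\x$ if $A$ contains the box
$$
\{\y:\ y_i\ge x_i\mbox{ for }i\in K^+,\quad y_i\le x_i\mbox{ for }i\in K^-\}.
$$
Suppose $(K_r^+,K_r^-)$ certifies $A_r$ at $\x$, the $K_r^+$ are pairwise disjoint, and the $K_r^-$ are pairwise disjoint. Then the boxes are separated, since a value below $x_i$ violates at most one of them and so does a value above $x_i$. Thus (\ref{main}) allows a coordinate to serve two events at once, as a lower bound for one and an upper bound for the other. For $A_1$ increasing and $A_2$ decreasing we may take $(\N,\emptyset)$ and $(\emptyset,\N)$, and independent $Y$ then yields Harris's inequality.

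For an instance that mixes the two effects, give the edges of a finite graph independent non-negative lengths, and let $t(u,v)$ be the resulting distance. Let $H$ be the event that $t(u_0,v_0)\ge b$ and that there are edge-disjoint paths from $u_r$ to $v_r$ of length at most $a_r$, $r\in\M$. Take $K_r^-$ to be the $r$th path, $K_1^+$ to be the set of all edges, and the other $K_r^+$ empty. Then $P(H)$ is at most the probability, under any adapted coupling, that $t(u_0,v_0)\ge b$ in the first sample and $t(u_r,v_r)\le a_r$ in the $r$th sample for every $r$.
\end{example}

\section{Proofs}\label{proofs}

\subsection{A Common Set of Distinct Representatives}

Let $[N]=\{1,\ldots,N\}$ and $V=[N]^{\N}$. We first define the discrete form of an adapted coupling. A \emph{scheme} on the empty index set carries no data. A scheme on a nonempty index set $J$ consists of
\begin{itemize}
\item a first index $i\in J$,
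\item permutations $\tau_1,\ldots,\tau_m$ of $[N]$, and
\item a subscheme on $J\setminus\{i\}$ for each $v\in[N]$.
\end{itemize}
Given a scheme on $\N$ and $w\in V$, we read the coordinate $w_i$ with the first index, pass to the subscheme for $v=w_i$, and continue. In this way each coordinate $i$ receives permutations $\tau^w_{i,1},\ldots,\tau^w_{i,m}$. The $r$th \emph{output} of the scheme at $w$ is the point $(\tau^w_{i,r}(w_i))_{i\in\N}$ of $V$.

\begin{theorem}\label{sdr}
Consider two schemes on $\N$. Let the first have permutations $\tau^w_{i,r}$ and outputs $\xi_r(w)$, and let the second have outputs $\eta_r(z)$. Let $W\subseteq V$. Suppose that each $w\in W$ is given boxes $R^r(w)\subseteq V$, $r\in\M$, with $\xi_r(w)\in R^r(w)$, such that
\begin{equation}\label{sepdisc}
\mbox{for each $i$ and $v$, at most one $r$ has }\ \tau^w_{i,r}(v)\notin R^r_i(w).
\end{equation}
Then there are a set $Z\subseteq V$ and bijections $\sigma_1,\ldots,\sigma_m:W\to Z$ such that
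$$
\eta_r(\sigma_r(w))\in R^r(w)\quad\mbox{for all $w\in W$ and $r\in\M$.}
$$
\end{theorem}

Let $M_{i,r}$, for $i\in\N$ and $r\in\M$, be $N\times N$ matrices whose entries are independent indeterminates. For a field $\F$, let $\F(M)$ be the field of rational functions in all these entries. Put
$$
M_r=\bigotimes_{i\in\N}M_{i,r},
$$
a matrix with rows and columns indexed by $V$. For a permutation $\tau$ of $[N]$, let $\Pi(\tau)$ be the matrix whose row $\tau(v)$ is the unit vector $e_v$, so that $(\Pi(\tau)a)(\tau(v))=a(v)$.

The proof of Theorem \ref{sdr} consists of two lemmas. The first involves only the first scheme, and the second only the second.

\begin{lemma}\label{first}
There are linearly independent vectors $u(w)\in\mathbb{Q}(M)^V$, $w\in W$, such that $M_ru(w)$ vanishes outside $R^r(w)$ for every $w$ and $r$.
\end{lemma}

\noindent{\bf Proof:}
Fix $w\in W$ and $i\in\N$, and define an $N\times N$ matrix $\Gamma$ row by row. If $\tau^w_{i,r}(v)\notin R_i^r(w)$ for some $r$, let row $v$ of $\Gamma$ be row $\tau^w_{i,r}(v)$ of $M_{i,r}$. By (\ref{sepdisc}) this $r$ is unique. If there is no such $r$, let row $v$ be $e_v$. With ${\rm adj}$ denoting the adjugate, set
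$$
u_i(w)={\rm adj}(\Gamma)\,e_{w_i}\quad\mbox{and}\quad u(w)=\bigotimes_{i\in\N}u_i(w).
$$
The entries of $u_i(w)$ are polynomials in $M_{i,1},\ldots,M_{i,m}$ alone.

Let $s\notin R_i^r(w)$ and write $s=\tau^w_{i,r}(v)$. Then $v\ne w_i$, because $\xi_r(w)\in R^r(w)$. Since $\Gamma u_i(w)=(\det\Gamma)e_{w_i}$, we get
$$
(M_{i,r}u_i(w))(s)=(\Gamma u_i(w))(v)=0.
$$
So $M_ru(w)=\bigotimes_iM_{i,r}u_i(w)$ vanishes outside $R^r(w)$.

For independence we show, by induction on $n$, that the polynomial
$$
\Delta=\det\big(u(w)(w')\big)_{w',w\in W}
$$
is not zero. For $n=0$ it equals $1$. Otherwise let $i$ be the first index of the scheme. Its permutations $\tau_r=\tau^w_{i,r}$ do not depend on $w$. Substitute $M_{i,r}=\Pi(\tau_r)$ for all $r$. For every $w$, the matrix $\Gamma$ of coordinate $i$ becomes the identity, so $u_i(w)$ becomes $e_{w_i}$. The matrix defining $\Delta$ therefore becomes block diagonal, with one block for each set $\{w\in W:w_i=v\}$. That block is the matrix given by the same construction for the $v$th subscheme, with coordinate $i$ deleted from the points and boxes. By induction its determinant is a nonzero polynomial in the remaining indeterminates. The product of these determinants is nonzero, and hence so is $\Delta$. \qed

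\begin{lemma}\label{second}
Let $\F$ be any field and let $L$ be a $d$-dimensional subspace of $\F(M)^V$. There is a set $Z\subseteq V$ with $|Z|=d$ such that, for every $r\in\M$, the map
\begin{equation}\label{eval}
L\to\F(M)^Z,\qquad u\mapsto\big((M_ru)(\eta_r(z))\big)_{z\in Z}
\end{equation}
is bijective.
\end{lemma}

\noindent{\bf Proof:}
We use induction on $n$, for all fields at once. The cases $n=0$ and $d=0$ are trivial. Let $i$ be the first index of the second scheme and $\tau_1,\ldots,\tau_m$ its permutations. Write $V=[N]\times V'$, where the first factor is coordinate $i$. Let $M'$ denote the indeterminates of the other coordinates, and put $M'_r=\bigotimes_{j\ne i}M_{j,r}$. If $\eta_r^v$ are the outputs of the $v$th subscheme, then
$$
\eta_r(v,z')=(\tau_r(v),\eta_r^v(z')).
$$

Take a new indeterminate $t$ and new matrices of indeterminates $B_1,\ldots,B_m$, and let $\K=\F(B)(M')$. The substitution
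$$
M_{i,r}=\Pi(\tau_r)+tB_r,\qquad r\in\M,
$$
embeds $\F(M)$ in $\K(t)$, because the substituted entries are algebraically independent over $\F(M')$. Bijectivity of (\ref{eval}) is unaffected by extending the field, so we may work over $\K(t)$.

Take a $V\times d$ matrix whose columns form a basis of $L$. Among its nonsingular $d\times d$ submatrices choose one whose determinant has least order at $t=0$, and multiply on the right by its inverse. By Cramer's rule the resulting basis matrix $U(t)$ has no pole at $t=0$. It also contains an identity submatrix. So the column space $L_0\subseteq\K^V$ of $U(0)$ has dimension $d$.

Split each $a\in\K^V$ into blocks $a_1,\ldots,a_N\in\K^{V'}$, and for $v\in[N]$ let
$$
L_v=\{a_v:\ a\in L_0,\ a_1=\cdots=a_{v-1}=0\}.
$$
Then $\sum_{v=1}^N\dim L_v=d$. Apply the induction hypothesis, with ground field $\F(B)$, to $L_v$ and the $v$th subscheme. This gives sets $Z_v\subseteq V'$ with $|Z_v|=\dim L_v$. Let $Z=\{(v,z'):z'\in Z_v\}$, so that $|Z|=d$.

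Fix $r$. In the basis $U(t)$, the matrix of (\ref{eval}) has no pole at $t=0$. At $t=0$ we have $M_r=\Pi(\tau_r)\otimes M_r'$, so the matrix there represents the map
$$
L_0\to\K^Z,\qquad a\mapsto\big((M'_ra_v)(\eta_r^v(z'))\big)_{(v,z')\in Z}.
$$
This map is injective. Indeed, the first nonzero block $a_v$ of a nonzero $a\in L_0$ lies in $L_v$, and by the choice of $Z_v$ it gives a nonzero entry at some $(v,z')\in Z$. Hence the determinant of (\ref{eval}) is nonzero at $t=0$, and so it is nonzero. \qed

\medskip
\noindent{\bf Proof of Theorem \ref{sdr}:}
Apply Lemma \ref{second} to the span of the vectors of Lemma \ref{first}. We obtain $Z$ with $|Z|=|W|$ such that for every $r$,
$$
\det\big((M_ru(w))(\eta_r(z))\big)_{z\in Z,\,w\in W}\ne0.
$$
Some term in the expansion of this determinant is nonzero. That is, there is a bijection $\sigma_r:W\to Z$ with $(M_ru(w))(\eta_r(\sigma_r(w)))\ne0$ for all $w$. By Lemma \ref{first}, $\eta_r(\sigma_r(w))\in R^r(w)$. \qed

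\subsection{Finite Spaces}

\begin{proposition}\label{finite}
Let $S$ be finite, let $X$ and $Y$ be adapted couplings, and let $f^1,\ldots,f^m:S\to[0,\infty)$. For an array $x$, let
$$
T(x)=\max\sum_r\min_{R^r}f^r,
$$
the maximum being over boxes that are separated for $X$ and satisfy $\x^r\in R^r$ for all $r$. Then for every real $c$,
\begin{equation}\label{stoploss}
E\,(T(X)-c)_+\le E\Big(\sum_rf^r(\Y^r)-c\Big)_+.
\end{equation}
\end{proposition}

\noindent{\bf Proof:}
The choice $R^r=S$ shows that $T$ is defined on all arrays. Let $\Sigma_i\subseteq S_i^m$ be the support of the row $X_i$. Boxes are separated exactly when, for each $i$, no $a\in\Sigma_i$ has $a^r\notin R_i^r$ for two values of $r$. We keep the sets $\Sigma_i$ and the function $T$ fixed while we modify the couplings.

\smallskip
\emph{Step 1: decision trees.}
A \emph{tree coupling} specifies, for each sequence of rows already drawn, an unused index $i$ and a law $\mu$ on $S_i^m$ whose marginals all equal $P_i$. Row $i$ is then drawn from $\mu$.

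Define a value on partial arrays by backward induction. On a complete array $x$ it is $(T(x)-c)_+$. On a partial array it is the maximum expected value after one more row, over unused $i$ and over such laws $\mu$ supported in $\Sigma_i$. For each $i$ these laws form a compact set, which contains the law of $X_i$. Given ${\cal F}_{k-1}$, the conditional law of the row $X_{I_k}$ belongs to the set for $i=I_k$. So the value is a supermartingale as $X$ is revealed, and it is a martingale under the tree coupling that makes the maximizing choices.

Replacing $X$ by this tree coupling therefore does not decrease the left side of (\ref{stoploss}). In the same way, minimizing over all $i$ and $\mu$, we replace $Y$ by a tree coupling without increasing the right side.

\smallskip
\emph{Step 2: rational laws.}
For each $i$, consider the finitely many laws attached to nodes with index $i$ in the two trees. They are non-negative and have mass one, all their marginals agree, and those of the first tree vanish outside $\Sigma_i$. These linear constraints have integer coefficients, so their rational solutions are dense in their real solutions. Both sides of (\ref{stoploss}) are polynomials in the node laws. We may therefore assume, after perturbing the common marginals $P_i$, that all node probabilities are multiples of $1/N$.

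\smallskip
\emph{Step 3: schemes.}
Choose $\pi_i:[N]\to S_i$ taking each value $s$ exactly $NP_i(s)$ times, and let $\pi:V\to S$ be the product map. At a node with index $i$ and law $\mu$, list rows $a_1,\ldots,a_N\in S_i^m$ so that each row $a$ appears $N\mu(a)$ times. Since the $r$th marginal of $\mu$ is $P_i$, there is a permutation $\tau_r$ with $\pi_i(\tau_r(v))=a_v^r$ for all $v$. Attach to $v$ the subtree that follows the row $a_v$.

This turns the two trees into schemes, with outputs $\xi_r$ and $\eta_r$. For $w$ and $z$ uniform on $V$, the arrays $x(w)$ and $y(z)$ with columns
$$
\x^r(w)=\pi(\xi_r(w))\quad\mbox{and}\quad\y^r(z)=\pi(\eta_r(z))
$$
have the laws of $X$ and $Y$.

Let $W=\{w:T(x(w))>c\}$. For $w\in W$, take boxes attaining $T(x(w))$ and let $R^r(w)$ be their inverse images under $\pi$. Condition (\ref{sepdisc}) holds because every listed row $a_v$ of the first tree lies in the corresponding $\Sigma_i$. Theorem \ref{sdr} now supplies $Z$ and $\sigma_1,\ldots,\sigma_m$, and
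\begin{align*}
\sum_{w\in V}(T(x(w))-c)_+
&\le\sum_{w\in W}\Big(\sum_rf^r\big(\y^r(\sigma_r(w))\big)-c\Big)\\
&=\sum_{z\in Z}\Big(\sum_rf^r(\y^r(z))-c\Big)
\le\sum_{z\in V}\Big(\sum_rf^r(\y^r(z))-c\Big)_+.
\end{align*}
The equality holds because all the $\sigma_r$ have the same image. Dividing by $|V|$ gives (\ref{stoploss}). \qed

\subsection{Proofs of Theorems \ref{functions} and \ref{events}}

\noindent{\bf Proof of Theorem \ref{functions}:}
Truncating the functions of an admissible tuple leaves it admissible. So by monotone convergence we may assume in both parts that ${\cal A}$ is finite and the $h_\alpha^r$ are bounded. Since each $\Y^r$ has law $P$, we may also replace $f^r$ by $\max_\alpha h_\alpha^r$, which does not increase the right sides.

Consider $(a)$. An increasing convex $\varphi$ can be written as $\varphi(t)=\varphi(0)+\int(t-c)_+\,d\lambda(c)$ for a measure $\lambda$ on $[0,\infty)$. So it is enough to take $\varphi(t)=(t-c)_+$. Changing one function $h_\alpha^r$ by $\varepsilon$ in $L^1(P)$ then changes each side by at most $\varepsilon$. By the approximation in Section \ref{appendix}, we may assume that all the functions in tuples of type (i) are constant on the cells of a product of finite measurable partitions of the $S_i$. Refine these partitions so that the sides of all boxes in tuples of type (ii) are unions of cells.

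Now replace each $S_i$ by its set of cells. The coarsened arrays are adapted couplings for the same filtrations, and every tuple remains admissible. By Proposition \ref{finite} it suffices to check that
\begin{equation}\label{compare}
\sum_rh_\alpha^r(\x^r)\le T(x)\quad\mbox{for every array $x$ and every $\alpha$.}
\end{equation}
If the tuple is of type (i), with $h_\alpha^r$ depending on $K_r$, use the boxes $[\x^r]_{K_r}$. If it is of type (ii), use $R^r$ when $\x^r\in R^r$ and $S$ otherwise. In both cases the boxes are separated, the $r$th contains $\x^r$, and $f^r\ge h_\alpha^r(\x^r)$ throughout it. This proves (\ref{compare}), and hence $(a)$.

For $(b)$, the tuples $(\log(1+h_\alpha^r/\varepsilon))_{r\in\M}$ are admissible for every $\varepsilon>0$. Applying $(a)$ to them with $\varphi(t)=\varepsilon^me^t$ gives
$$
E\Big\{\max_\alpha\prod_r\big(\varepsilon+h_\alpha^r(\X^r)\big)\Big\}\le E\Big\{\prod_r\big(\varepsilon+f^r(\Y^r)\big)\Big\}.
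$$
All the functions are bounded, so we may let $\varepsilon\to0$. \qed

\medskip
\noindent{\bf Proof of Theorem \ref{events}:}
Apply $(b)$ with $f^r=\one_{A_r}$ to the zero tuple together with all tuples $(\one_{R^1},\ldots,\one_{R^m})$ for which the boxes are separated and $R^r\subseteq A_r$. \qed

\section{Sharpness of the Hypotheses}\label{sharp}

We first show that separation is necessary even for one fixed choice of boxes.

\begin{proposition}
Let $S$ be finite and let $X$ be a coupling with independent rows. Suppose that boxes $R^1,\ldots,R^m$ satisfy
$$
0<\Pr(\X^r\in R^r\mbox{ for all }r)\le\Pr(\Y^r\in R^r\mbox{ for all }r)
$$
for every coupling $Y$ with independent rows. Then the boxes are separated for $X$.
\end{proposition}

\noindent{\bf Proof:}
Fix $i$, and let $F_r=\{X_i^r\notin R_i^r\}$ and $q_r=\Pr(F_r)$. Lay arcs of lengths $q_1,\ldots,q_m$ end to end around a circle of length one, and pick a uniform point. Draw $Y_i^r$ from $P_i$ conditioned to lie outside $R_i^r$ if the point is in the $r$th arc, and conditioned to lie inside otherwise. Let the other rows of $Y$ have the same laws as those of $X$.

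Both probabilities in the hypothesis are products over rows. Cancelling the common positive factors gives
$$
0<1-\Pr\Big(\bigcup_rF_r\Big)\le\max\Big(0,\ 1-\sum_rq_r\Big).
$$
So the union bound for the $F_r$ is an equality, and their pairwise intersections are null. \qed

\medskip
Thus Theorem \ref{events} lets the outcome choose among all the tuples of boxes that could be allowed individually.

Next, the class of test functions in $(a)$ cannot be enlarged. In particular, the stochastic ordering found for monotone functions in \cite{gori} does not extend to general ones. The example in the proof is a variant of the one-bit example in \cite{bk}.

\begin{proposition}
Suppose that $\varphi:[0,\infty)\to[0,\infty)$ satisfies $(a)$ whenever $m=2$, $P$ is uniform on $S=\{0,1\}$, $X$ is diagonal and $Y$ is independent. Then $\varphi$ is increasing and convex.
\end{proposition}

\noindent{\bf Proof:}
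Constant functions show that $\varphi$ is increasing. For $a,b\ge0$ let $f^1(x)=a+b\one(x=0)$ and $f^2(x)=b\one(x=1)$, and use the two admissible tuples $(f^1,0)$ and $(a,f^2)$. The supremum in $(a)$ is identically $a+b$, so
$$
\varphi(a+b)\le\tfrac14\varphi(a)+\tfrac12\varphi(a+b)+\tfrac14\varphi(a+2b).
$$
Hence $\varphi$ is midpoint convex, and being monotone it is convex. \qed

\begin{remark}
For two increasing events and independent $Y$, Gladkov \cite{glad} allows the certificates to overlap in those rows that an adapted $X$ draws with independent entries. This is not possible for general events. Take two fair bits, $A_1=\{x_1=1\mbox{ or }x_2=0\}$ and $A_2=\{x_1=1\mbox{ or }x_2=1\}$. Draw the first row diagonally. Draw the second diagonally if the first is $1$, and independently if it is $0$.

In the former case the two events always occur disjointly. In the latter they both occur with probability $1/4$, certified by the independent row. The total probability is $5/8$, whereas $P(A_1)P(A_2)=9/16$.
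\end{remark}

\begin{remark}
Theorem \ref{functions} covers increasing convex functions of sums. We do not know whether, for every $m$, these can be replaced by arbitrary increasing supermodular functions of the $m$ values.
\end{remark}

\section{Appendix on Measurability}\label{appendix}

To see that each sample of an adapted coupling has law $P$, fix $r$ and a box $D$. By Definition \ref{adapted}, the variables
$$
\prod_{l\le k}\one(X^r_{I_l}\in D_{I_l})\prod_{i\notin\{I_1,\ldots,I_k\}}P_i(D_i),\qquad k=0,\ldots,n,
$$
form a martingale. It starts at $P(D)$ and ends at $\one(\X^r\in D)$, and boxes determine the law of $\X^r$.

Next let $h\ge0$ be bounded and measurable and depend only on the coordinates in $K$. Finite unions of boxes form an algebra that generates the product sigma algebra on these coordinates. So $h$ is a limit in $L^1(P)$ of non-negative linear combinations of indicators of boxes that also depend only on $K$. Any finite number of such combinations are constant on the cells of a single product of finite partitions. This is the approximation used for Theorem \ref{functions}, and it preserves admissibility of type (i).

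Finally, Corollary \ref{dual} uses two facts from \cite{gori}: that $\underline f_K$ is measurable, and that $\underline f_K\le f$ almost surely. Let $P_{K^c}$ be the product measure on the coordinates outside $K$. For real $c$,
$$
\underline f_K(\x)<c\quad\mbox{if and only if}\quad P_{K^c}\{\y_{K^c}:f(\x_K,\y_{K^c})<c\}>0.
$$
The probability on the right is a measurable function of $\x_K$ by Tonelli's theorem, which gives the first fact. For each fixed $\x_K$, the inequality $\underline f_K\le f$ holds $P_{K^c}$ almost surely by definition, so a second use of Tonelli's theorem gives the other.

\end{document}
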